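\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cell}{cell}
\DeclareMathOperator{\pr}{pr}
\newcommand{\AK}{\mathbf A_K}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Undecidability of the Brauer--Manin obstruction]{Undecidability of the Brauer--Manin Obstruction in Positive Characteristic}
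\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14G12, 14F22, 14G17, 11U05, 03D35}
\keywords{Rational points, Brauer--Manin set, undecidability, tilings, positive characteristic}

\begin{document}

\begin{abstract}
Over any global field of positive characteristic, no algorithm decides whether a smooth projective variety has empty Brauer--Manin set. The orders of the obstructing classes admit no computable bound, and there is a smooth projective variety whose Brauer--Manin set is non-empty but has no computable point.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global field with ring of adeles $\AK$, and let $X$ be a smooth, projective, geometrically integral variety over $K$. The Brauer--Manin set
\[
X(K)\subseteq X(\AK)^{\Br}\subseteq X(\AK)
\]
is the standard approximation to the set of rational points, and it is useful to the extent that it can be determined. In characteristic $p$, Bernasconi and Valloni \cite{BV26} recently determined it, away from a set of measure zero, for certain surfaces violating Kodaira vanishing. Their work adds to a short list of varieties whose Brauer--Manin set has an explicit description, and one would like to know how far this list can be extended.

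The least one could ask of a general description is that it tell us whether $X(\AK)^{\Br}$ is empty. Whether the Brauer--Manin set can be computed is a basic question of the subject (see the survey \cite{Vir23}). In this article we show that the answer is negative over every global function field.

\begin{theorem}[See Theorem \ref{thm: tilings}]\label{thm: undecidable}
Let $K$ be a global function field. There is no algorithm which, given equations for a smooth, projective, geometrically integral variety $X$ over $K$, decides whether $X(\AK)^{\Br}=\emptyset$. This remains true for varieties of a suitable fixed dimension, independent of $K$.
\end{theorem}

In fact we attach to each Turing machine a variety which has a Brauer--Manin obstruction exactly when the machine halts. The dimension is $542$, and we have not tried to lower it.

Since $X(\AK)$ is compact, an obstruction is always produced by finitely many Brauer classes. One cannot predict where to look for them. For an integer $b$, let $\Br(X)_{\le b}$ be the group of classes whose order has no prime factor larger than $b$.

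\begin{theorem}\label{thm: orders}
Let $K$ be a global function field. There is no algorithm which attaches an integer $b$ to each $X$ as above in such a way that $X(\AK)^{\Br}=\emptyset$ implies $X(\AK)^{\Br(X)_{\le b}}=\emptyset$.
\end{theorem}

These statements concern infinitely many varieties at once. The next one rules out an explicit description for a single variety. Call an adelic point $(x_v)$ \emph{computable} if some algorithm, given a place $v$, approximates $x_v$ to any prescribed precision.

\begin{theorem}\label{thm: noncomputable}
Over every global function field $K$ there is a smooth, projective, geometrically integral variety $X$ such that $X(\AK)^{\Br}$ is non-empty and contains no computable point.
\end{theorem}

All three theorems are unconditional. The proofs rely on constant field extensions, and they say nothing about number fields.

Let us compare these results with earlier work. Over number fields, Kresch and Tschinkel \cite{KT08,KT11} gave algorithms for Brauer--Manin sets under hypotheses which include a torsion-free geometric Picard group, and together with Hassett they treated K3 surfaces of degree two \cite{HKT13}. Poonen \cite{Poo06} explained how an obstruction, if there is one, is found by exhaustive search. Creutz and Viray \cite{CVi18} studied whether the degree of $X$ controls the primes which matter for the obstruction, and it is shown in \cite{BPP23} that arbitrarily many classes may be needed. Theorem \ref{thm: orders} shows that over function fields no computable invariant can play the role proposed for the degree.

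Over global function fields the Brauer--Manin set is understood for many subvarieties of abelian varieties \cite{PV10,Cre25} and for non-isotrivial curves \cite{CVo23}. Its $p$-primary part is studied in \cite{Val24,BV26,LS26}. For integral points on \emph{affine} varieties in characteristic $p$ the obstruction is the only one \cite{HV13}, so that deciding it amounts to Hilbert's tenth problem. Our proof does not use Hilbert's tenth problem, and it runs in the opposite direction: a halting machine produces an obstruction, not a point.

\subsection*{Plan of the article and proofs}
Section \ref{sec: geometry} is geometric. Given a projective scheme $V$ over an abelian variety $Z$, we construct in Theorem \ref{thm: realisation} a smooth projective variety whose Brauer--Manin set maps onto the set of points of $Z(\AK)^{\Br}$ that lift to $V(\AK)$. The scheme $V$ may be singular and disconnected, so it can impose strong conditions at infinitely many places. The idea of placing $V$ in a fibre over a base with finitely many rational points is due to Poonen \cite{Poo10}.

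In Section \ref{sec: tilings} we encode the domino problem in such conditions. We use the Weil restriction $A$ of a constant supersingular elliptic curve along an extension $K'/K$ of degree $72$ with Galois group $S_{72}$, and we take $Z=A^2$. A prime $\ell$ is assigned to a cell of the grid $\Z_{\ge0}^2$ according to the powers of $2$ and $3$ in the order of Frobenius modulo $\ell$. An element of $\widehat\Z$ can then store one tile in each cell. At a place of degree $2^a3^b$ which is inert in $K'$, three cyclotomic factors of the reduction of $A$ involve, apart from $3$, only the primes in the cells $(a,b)$, $(a+1,b)$ and $(a,b+1)$ respectively. A local condition can therefore require three neighbouring tiles to match. The main step is Proposition \ref{prop: soundness}, which shows that for \emph{every} point of the Brauer--Manin set, all the places that see a given cell read the same tile in it. This follows from Weil's bound for character sums and the double transitivity of $S_{72}$.

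\section{Brauer--Manin sets with prescribed local conditions}\label{sec: geometry}

After fixing notation, we compute the Brauer group of a family of hypersurfaces, including its $p$-primary part. We then prove Theorem \ref{thm: realisation}, which is the main result of the section.

\subsection{Conventions and notations}
\begin{enumerate}
\item $K$ is a global function field of characteristic $p$ with constant field $\F_q$. For a place $v$ we write $K_v$ for the completion, $\cO_v$ for its ring of integers, and $\deg v$ for the degree of the residue field over $\F_q$.
\item A variety is \emph{nice} if it is smooth, projective and geometrically integral.
\item For a projective $K$-scheme $V$ we have $V(\AK)=\prod_vV(K_v)$.
\item We put $\Br(X)=H^2_{\text{\'et}}(X,\Gm)$. If $X$ is regular and integral, this group injects into the Brauer group of the function field. Our general reference is \cite{CTS21}.
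\item Projective schemes are given by homogeneous equations. The field $K$ is fixed, so any finite amount of data depending only on $K$ may be built into an algorithm.
\item $\Phi_k$ is the $k$-th cyclotomic polynomial.
\end{enumerate}

\subsection{Brauer groups}
We use the following purity theorem, due to Gabber in characteristic $p$ (see \cite[Theorems 1.1.3 and 1.1.4]{CS24}). The torsion subgroup of $H^2_{\text{\'et}}(-,\Gm)$ of a Noetherian scheme does not change when one removes a closed subset along which every local ring is a complete intersection of dimension at least $4$, or is regular of dimension at least $2$.

\begin{lemma}\label{lem: hypersurface}
Let $W\subset\PP^N_F$ be a smooth hypersurface over a field $F$, with $N\ge4$. Then $\Br(F)\to\Br(W)$ is bijective.
\end{lemma}

\begin{proof}
Let $U$ be the affine cone over $W$ and $U^\circ$ the complement of the vertex. By purity, $\Br(U)_{\rm tors}=\Br(U^\circ)$. The vertex is an $F$-point, so $\Br(F)$ injects into this group, and hence into $\Br(W)$.

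Let $\alpha\in\Br(W)$, and let $\widetilde\alpha\in\Br(U)$ extend its pullback to $U^\circ$. The pullbacks of $\widetilde\alpha$ along scalar multiplication and along the projection $U^\circ\times\mathbb A^1\to U$ agree on $U^\circ\times\Gm$. They therefore agree on the regular scheme $U^\circ\times\mathbb A^1$. Restricting to $U^\circ\times\{0\}$, we see that $\alpha$ becomes constant on $U^\circ$. Since $U^\circ\to W$ has a rational section, $\alpha$ is constant.
\end{proof}

\begin{lemma}\label{lem: fibration}
Let $Y$ and $X\subset Y\times\PP^N$ be nice varieties, with $N\ge4$. Suppose that the generic fibre of $X\to Y$ is a smooth hypersurface, and that the fibres over points of codimension one are geometrically integral hypersurfaces. Then $\Br(Y)\to\Br(X)$ is bijective.
\end{lemma}

\begin{proof}
By Lemma \ref{lem: hypersurface} the map is injective, and every $\alpha\in\Br(X)$ comes from some $\beta\in\Br(K(Y))$. By purity it suffices to show that $\beta\in\Br(\cO_{Y,y})$ for each point $y$ of codimension one.

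For a discrete valuation ring $R$ with fraction field $F$ and residue field $k$, let $\Br'(F)$ be the group of classes which die over the fraction field of the strict henselisation $R^{\rm sh}$. It equals $H^2(R,j_*\Gm)$, where $j$ is the inclusion of the generic point. The valuation sequence gives an exact sequence
\[
\Br(R)\to\Br'(F)\xrightarrow{\ \partial\ }H^1(k,\Q/\Z),
\]
which is functorial for extensions of ramification index one.

Take $R=\cO_{Y,y}$. The fibre $X_y$ is generically smooth, so $X$ has a section over $R^{\rm sh}$. As $\Br(R^{\rm sh})=0$, we get $\beta\in\Br'(K(Y))$. The local ring of $X$ at the generic point of $X_y$ has ramification index one over $R$, and $\alpha$ is unramified there. Thus $\partial\beta$ dies in $H^1(k(X_y),\Q/\Z)$. Since $k$ is algebraically closed in $k(X_y)$, it follows that $\partial\beta=0$.
\end{proof}

The next lemma is needed only for Theorem \ref{thm: orders}.

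\begin{lemma}\label{lem: translation}
Let $Z$ be an abelian variety over $K_v$, and let $z\in Z(K_v)$ be a torsion point of order prime to $n$. Then translation by $z$ acts trivially on $\Br(Z)[n]$.
\end{lemma}

\begin{proof}
Among $\langle z\rangle$-modules killed by $n$, those with trivial action are closed under subquotients and extensions. We may therefore assume that $n$ is prime. If $n\ne p$, we use the Kummer and Hochschild--Serre sequences, since translations act trivially on geometric \'etale cohomology.

If $n=p$, then $\Br(Z)[p]$ is a quotient of $H^1_{\text{\'et}}(Z,\Gm/p)$. Let $\Omega^1$ be the sheaf of absolute differentials and $\Omega^1_{\rm cl}$ the subsheaf of closed forms. The Cartier operator and Frobenius give equivariant exact sequences of \'etale sheaves
\begin{gather*}
0\to\Gm/p\to\Omega^1_{\rm cl}\to\Omega^1\to0,\qquad
0\to d\cO_Z\to\Omega^1_{\rm cl}\to\Omega^1\to0,\\
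0\to\cO_Z\to\cO_Z\to d\cO_Z\to0.
\end{gather*}
Moreover $\Omega^1$ is an extension of $\Omega^1_{Z/K_v}$ by $\cO_Z\otimes\Omega^1_{K_v}$, and both of these sheaves have bases of invariant sections. The claim follows because translations act trivially on each $H^i(Z,\cO_Z)$.
\end{proof}

\subsection{Realising local conditions}

\begin{theorem}\label{thm: realisation}
Fix a nice variety $Z$ over $K$ and an integer $N\ge4$. There is an algorithm which, given a closed subscheme $V\subset Z\times\PP^N$ with projection $\pr\colon V\to Z$, produces a nice variety $X$ of dimension $2(\dim Z+N)$ and a morphism $f\colon X\to Z$ with the following properties:
\begin{enumerate}
\item[(i)] $f\bigl(X(\AK)^{\Br}\bigr)=\pr\bigl(V(\AK)\bigr)\cap Z(\AK)^{\Br}$;
\item[(ii)] if $\pr(V(\AK))$ meets $Z(\AK)^{\Br(Z)_{\le b}}$, then $X(\AK)^{\Br(X)_{\le b}}\ne\emptyset$.
\end{enumerate}
\end{theorem}

\begin{proof}
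We first replace $V$ by a single equation. Let $f_0,\dots,f_k$ be sections of a very ample line bundle $\mathcal M_0$ on $Z\times\PP^N$ which define $V$. Choose $t\in K\setminus K^p$ and a power $Q$ of $p$ with $Q>\max(k,1)$. Put
\[
F=\sum_{j=0}^k t^jf_j^Q\in H^0(\mathcal M),\qquad \mathcal M=\mathcal M_0^{\otimes Q}.
\]
Since $K_v/K$ is separable, $1,t,\dots,t^k$ are linearly independent over $K_v^Q$. Hence, for every $v$, the $K_v$-points at which $F$ vanishes are exactly those of $V$.

Next we choose the base. Fix a nice non-isotrivial curve $T_0$ of genus at least $2$ with a rational point. The set $T_0(K)$ is finite \cite{Sam66} and equals $T_0(\AK)^{\Br}$ \cite[Theorem 1.1]{CVo23}. Let $s=\dim Z+N+1$ and $T=T_0^s$. Then $\Delta=T(K)$ is finite and non-empty, and $T(\AK)^{\Br}=\Delta$ by functoriality. Choose a very ample $\mathcal H$ on $T$ such that $\mathcal I_\Delta\otimes\mathcal H$ is globally generated and its sections embed $T\setminus\Delta$. Choose $w\in H^0(\mathcal H)$ with no zero on $\Delta$. For
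\[
u\in W=H^0(\mathcal I_\Delta\otimes\mathcal H)\otimes H^0(\mathcal M)
\]
let $X_u\subset T\times Z\times\PP^N$ be the hypersurface $wF+u=0$.

We claim that for general $u$ the variety $X_u$ is nice and satisfies the hypotheses of Lemma \ref{lem: fibration} over $Y=T\times Z$. Over $T\setminus\Delta$ the space $W$ generates $1$-jets, so a general $X_u$ is smooth there. At a point over $\Delta$, the vanishing of the derivative of $wF+u$ along $T$ imposes $s$ independent conditions on $u$. Such points form a set of dimension $s-1$, so a general $X_u$ is smooth everywhere. It is geometrically connected because it is an ample divisor.

At each point of $(T\setminus\Delta)\times Z$ the space $W$ surjects onto the space of forms of some fixed degree $d\ge2$ on $\PP^N$. The general such form is smooth. Those which do not define an integral hypersurface have codimension at least $2$, being a proper closed subset of the irreducible discriminant. As $\Delta\times Z$ has codimension at least $2$ in $Y$, the claim follows by counting dimensions.

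The conditions in the claim can be tested by elimination theory, and $K$ is infinite. We thus find a suitable $u\in W$ by enumeration. Let $X=X_u$, and let $f$ be the projection to $Z$.

A point of $X(\AK)^{\Br}$ lies over a point of $\Delta$, where the equation of $X$ becomes $F=0$. This gives the inclusion $\subseteq$ in (i). Conversely, a point of $\Delta$ defines an embedding $V\subset X$ over $Z$. By Lemma \ref{lem: fibration}, the restriction to $V$ of any class in $\Br(X)[n]$ is the pullback of a class in $\Br(Z)[n]$. This proves the other inclusion in (i), and also (ii).
\end{proof}

\section{Tilings}\label{sec: tilings}

We now apply Theorem \ref{thm: realisation} to the square of an isotrivial abelian variety. We recall what is needed about tilings, construct the abelian variety and the local conditions, and then pass from tilings to adelic points and back.

\subsection{Tile systems}
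A \emph{tile system} $\cT$ consists of a finite set of tiles $\{1,\dots,r\}$ and two binary relations, which say when one tile may stand immediately to the right of, or immediately above, another. A \emph{tiling} of a subset of $\Z^2$ is a map to the set of tiles which respects these relations. A triple $\tau=(\tau_1,\tau_2,\tau_3)$ is \emph{admissible} if $\tau_2$ may stand to the right of $\tau_1$ and $\tau_3$ may stand above $\tau_1$. By compactness, $\cT$ tiles $\Z^2$ if and only if it tiles arbitrarily large squares.

\begin{theorem}\label{thm: berger}
\leavevmode
\begin{enumerate}
\item {\rm (Berger \cite{Ber66})} There is an algorithm which attaches to a Turing machine a tile system that tiles $\Z^2$ if and only if the machine does not halt.
\item {\rm (Hanf, Myers \cite{Han74,Mye74})} There is a tile system that tiles $\Z^2$ but has no computable tiling of $\Z^2$.
\end{enumerate}
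\end{theorem}

\subsection{An isotrivial abelian variety}
Everything in this subsection depends only on $K$. Let $E$ be an elliptic curve over $\F_p$ with $p+1$ points, and let $\varphi$ denote the $q$-power Frobenius. On $E$ we have $\varphi^2=c$, where $c=\pm q$ is an integer. For $n\ge1$ put
\[
D_n=\Phi_6(c^n)=c^{2n}-c^n+1,\qquad \cell(n)=(\ord_2n,\ord_3n).
\]
We say that a prime $\ell\nmid 6p$ \emph{lies in the cell} $(a,b)\in\Z^2_{\ge0}$ if the order of $c$ modulo $\ell$ is $2^{a+1}3^{b+1}$ times an integer prime to $6$. A prime lies in at most one cell, and the primes in the cell $(a,b)$ are larger than $2^a3^b$.

\begin{lemma}\label{lem: cells}
The integer $D_n$ is prime to $2p$ and is not divisible by $9$. Every prime $\ell\neq3$ dividing $D_n$ lies in $\cell(n)$.
\end{lemma}

\begin{proof}
The values of $\Phi_6$ are odd and never divisible by $9$, and $p$ divides $c$. If $\ell\ne3$ divides $D_n$, then $c^n$ has order $6$ modulo $\ell$. So the order $o$ of $c$ satisfies $o=6\gcd(o,n)$, which gives $\ord_2o=1+\ord_2n$ and $\ord_3o=1+\ord_3n$.
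\end{proof}

Let $G=S_{72}$ be the group of permutations of $\Z/72$, and let $g\in G$ be the cycle $j\mapsto j+1$.

\begin{lemma}\label{lem: extension}
There is a Galois extension $L/K$ with group $G$ and constant field $\F_q$, together with distinct points $P_j\in E(L)$, for $j\in\Z/72$, which have sum zero and are permuted by $G$ in the natural way.
\end{lemma}

\begin{proof}
The kernel of the sum map $E^{72}\to E$ is geometrically integral, and its quotient by $G$ is the linear system $|72\cdot O|\cong\PP^{71}$. Hilbert's irreducibility theorem gives a $K$-point of $\PP^{71}$ whose fibre is the spectrum of a $G$-extension $L$ linearly disjoint from $K\F_{q^2}$. The only non-trivial cyclic quotient of $G$ has order $2$, so $L$ has constant field $\F_q$.
\end{proof}

Let $K'=K(P_0)$, an extension of degree $72$, and consider the Weil restriction
\[
A=R_{K'/K}(E_{K'}),\qquad P=P_0\in E(K')=A(K).
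\]
The Tate--Shafarevich group of $A$ is that of the constant elliptic curve $E_{K'}$, which is finite \cite[Theorem 3]{Mil68}. When this group is finite, the Brauer--Manin set of an abelian variety is the closure of its rational points (see \cite[Section 4]{PV10}, which rests on \cite{GAT07}). Therefore
\begin{equation}\label{eq: closure}
A^2(\AK)^{\Br}=\overline{A(K)^2}.
\end{equation}
The group $A(\AK)$ is profinite, and $\eta P$ lies in $\overline{A(K)}$ for every $\eta=(\eta_\ell)\in\widehat\Z$.

Let $C$ be the nice curve over $\F_q$ with function field $L$. The conjugates of a point $z\in A(K)$ form a $G$-equivariant morphism
\[
\mathbf z=(z_j)_{j\in\Z/72}\colon C\to E^{72},\qquad z_0=z,
\]
where $G$ permutes the factors. If $z_0-z_1$ is constant, then it is $G$-invariant, so it equals $z_0-z_2$, and hence $z\in E(K)$. It follows that $z\mapsto\deg(z_0-z_1)$ is a positive definite quadratic form on the finitely generated group $\Lambda=A(K)/E(K)$, which is thus a lattice. Let $(z,w)$ be the integral bilinear form with $(z,z)=2\deg(z_0-z_1)$, and let $\kappa\ge1$ be its discriminant.

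We call a place $v$ \emph{inert} if it is unramified in $L$ and $K'_v=K'\otimes_KK_v$ is a field. Equivalently, its Frobenius class is the class of $g$. Let $v$ be inert of degree $n$. The extension $K'_v/K_v$ is cyclic of degree $72$, and its Frobenius $\sigma_v$ acts on
\[
A(K_v)=E(K'_v)=E(\F_{q^{72n}})\times\{\text{kernel of reduction}\}.
\]
We call the points of the first factor \emph{constant}. On this factor $\sigma_v$ acts as $\varphi^n$. The second factor is a pro-$p$ group. For $i=1,2,3$ define
\[
\Psi_i(X)=\frac{X^{72}-1}{\Phi_{12i}(X)},\qquad
\rho_{v,i}\colon A(K_v)\to E(\F_{q^{72n}}),
\]
where $\rho_{v,i}(z)$ is the reduction of $\Psi_i(\sigma_v)z$.

\begin{lemma}\label{lem: rho}
Let $i\in\{1,2,3\}$.
\begin{enumerate}
\item If $v$ is inert of degree $n$, then $\rho_{v,i}$ vanishes on $D_{in}A(K_v)+E(K_v)$.
\item If moreover $\mathsf b\in C(\overline\F_q)$ lies over $v$ and $\varphi^n\mathsf b=g\mathsf b$, then a point $z\in A(K)$ satisfies $\rho_{v,i}(z)=0$ if and only if $\Psi_i(g)\mathbf z(\mathsf b)=0$.
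\item For each $m\ge1$ we have $m\rho_{v,i}(P)\ne0$ for all but finitely many inert $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Phi_{12i}(X)=\Phi_6(X^{2i})$. So the image of $\rho_{v,i}$ is killed by $\Phi_{12i}(\varphi^n)=D_{in}$. Together with $\Psi_i(1)=0$ this proves (1).

In (2) we have $g\mathbf z(\mathsf b)=\varphi^n\mathbf z(\mathsf b)$, and $z_0(\mathsf b)$ is the reduction of $z$. Hence the coordinates of $\Psi_i(g)\mathbf z(\mathsf b)$ are Galois conjugates of $\rho_{v,i}(z)$.

For (3), consider the span of the $P_j$ in $E(L)\otimes\Q$. It is a quotient of the irreducible representation $\Q^{72}/\Q(1,\dots,1)$, and it is non-zero because $P_0-P_1$ is not constant. So $\sum a_jP_j$ is torsion only if all the $a_j$ are equal. Since $\Psi_i$ is non-zero of degree less than $71$, the morphism $m\Psi_i(g)\mathbf P\colon C\to E^{72}$ is not constant, and it has finitely many zeros. Every inert place lies under a point $\mathsf b$ as in (2), so (3) follows.
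\end{proof}

\subsection{The local conditions}
Let $\cT$ be a tile system with $r$ tiles, and put
\[
m_0=72\,\kappa\, r!,\qquad m=r!\,m_0.
\]
Let $S$ be the finite set of places which are ramified in $L$, or are inert and satisfy $m\rho_{v,i}(P)=0$ for some $i$. By weak approximation there is a separable quadratic extension $K''/K$ in which every place of $S$ splits and some other place ramifies. Then $LK''/K$ has group $G\times\Z/2$. Its constant field is $\F_q$, since none of its three quadratic subfields is a constant extension. The set $S$ is computed from the zeros of the morphisms $m\Psi_i(g)\mathbf P$, and $K''$ is found by enumeration.

\begin{definition}
A place is \emph{active} if it is inert and does not split in $K''$.
\end{definition}

\begin{proposition}\label{prop: V}
One can construct from $\cT$ a closed subscheme
\[
V=V_*\cup\bigcup_{\tau\text{ admissible}}V_\tau\subset A^2\times\PP^{127}
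\]
such that the following hold for every place $v$ and every $(x,y)\in A^2(K_v)$.
\begin{enumerate}
\item The point $(x,y)$ lifts to $V_*(K_v)$ if and only if $v$ is not active.
\item If $v$ is active and $(x,y)$ lifts to $V_\tau(K_v)$, then
\begin{equation}\label{eq: condition}
\rho_{v,i}(y-\tau_ix)=0\quad\text{and}\quad m\rho_{v,i}(x)\ne0\qquad(i=1,2,3).
\end{equation}
\item Suppose that $v$ is active and that, for $i=1,2,3$, we have $\Psi_i(\sigma_v)(y-\tau_ix)=0$ and $m\Psi_i(\sigma_v)x$ is a non-zero constant point. Then $(x,y)$ lifts to $V_\tau(K_v)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $1\le k\le71$ let $F_k\subset L$ be the fixed field of $S_k\times S_{72-k}$. A place $v$ unramified in $L$ fails to be inert exactly when some $F_k$ embeds in $K_v$ over $K$. The places ramified in $L$ split in $K''$. Hence (1) holds for
\[
V_*=A^2\times\Spec\bigl(K''\times F_1\times\dots\times F_{71}\bigr).
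\]

We next express non-zero reduction by a closed condition. Let $\xi\colon E\to\PP^1$ be the $x$-coordinate of a Weierstrass equation. Taking norms of its two homogeneous coordinates, we obtain sections $\nu_0,\nu_1$ of a line bundle on $A$. For $v$ inert and $z\in A(K_v)$, they do not both vanish at $z$, and
\[
\nu_0(z)/\nu_1(z)=\Nm_{K'_v/K_v}\xi(z)\in K_v\cup\{\infty\}.
\]
This value lies in $\cO_v$ if and only if $z$ has non-zero reduction. It lies in the constant field $\F_v\subset K_v$ if $z$ is a non-zero constant point.

Let $K_{\rm sgn}\subset L$ be the quadratic extension of $K$ fixed by the alternating group. View $\Tr(u^2)$ and $\Nm(u)$, for $u\in K_{\rm sgn}\cong K^2$, as quadratic forms on $\PP^1$. Let $U\subset A\times\PP^1\times\PP^1$ be the closed subscheme with equation
\[
\nu_0(z)\Nm(u)\Nm(u')=\nu_1(z)\bigl(\Tr(u^2)\Nm(u')+\Tr(u'^2)\Nm(u)\bigr).
\]
The permutation $g$ is odd, so for $v$ inert the algebra $K_{\rm sgn}\otimes K_v$ is the unramified quadratic extension of $K_v$. Thus $\Nm(u)$ has no zero on $\PP^1(K_v)$, and
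\[
\Tr(u^2)/\Nm(u)=u/\bar u+\bar u/u\in\cO_v.
\]
When $u$ runs over the non-zero constants of this extension, $u/\bar u$ takes $\#\F_v+1$ values. So $u/\bar u+\bar u/u$ takes more than $\#\F_v/2$ values in $\F_v$, and every element of $\F_v$ is a sum of two of them. We conclude that every point of $A(K_v)$ which lifts to $U(K_v)$ has non-zero reduction, and that every non-zero constant point lifts.

Let $K_g\subset L$ be the fixed field of $g$. Since $\langle g\rangle$ acts simply transitively on $\Z/72$, we have $K'\otimes_KK_g=L$. Hence $A_{K_g}=R_{L/K_g}(E_L)$, and $g$ induces an automorphism $\sigma$ of this abelian variety. Define $V_\tau\subset A^2\times\Spec K_g\times(\PP^1)^6$ by
\[
\Psi_i(\sigma)(y-\tau_ix)=0,\qquad \bigl(m\Psi_i(\sigma)x,\,u_i,\,u_i'\bigr)\in U\qquad(i=1,2,3).
\]
Let $v$ be active. Under any $K$-embedding $K_g\to K_v$, the automorphism $\sigma$ acts on $A(K_v)$ as $\sigma_v^k$ with $k$ prime to $72$, and some embedding gives $k=1$. The latter embedding proves (3). For (2), note that the ideal generated by $\Psi_i$ in $\Z[X]/(X^{72}-1)$ consists of the elements which vanish at all $72$nd roots of unity of order different from $12i$. It is therefore stable under $X\mapsto X^k$. So $\Psi_i(\sigma_v^k)$ and $\Psi_i(\sigma_v)$ are multiples of each other, and \eqref{eq: condition} follows.

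Finally, we embed the disjoint union of the spectra of $K''$, $K_g$ and the $F_k$ in $\PP^1$, place $V_*$ over a rational point of $(\PP^1)^6$, and use the Segre embedding $(\PP^1)^7\subset\PP^{127}$.
\end{proof}

\subsection{From tilings to adelic points and back}
Let $\varepsilon\in\widehat\Z$ be given by $\varepsilon_\ell=0$ for $\ell\mid 6p$ and $\varepsilon_\ell=1$ otherwise.

\begin{lemma}\label{lem: completeness}
Let $v$ be active of degree $n$ and let $\tau$ be admissible. Let $\eta\in\widehat\Z$ satisfy $\eta_\ell=0$ for $\ell\mid6p$, and $\eta_\ell=\tau_i$ for all $\ell$ in $\cell(in)$ and $i=1,2,3$. Then $(\varepsilon P,\eta P)\in A^2(K_v)$ lifts to $V_\tau(K_v)$.
\end{lemma}

\begin{proof}
Both $\varepsilon$ and $\eta$ kill the kernel of reduction. By Lemmas \ref{lem: cells} and \ref{lem: rho}(1), the constant point $\rho_{v,i}(P)$ is the sum of a point killed by $3$ and a point whose order involves only primes in $\cell(in)$. Hence
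\[
(\eta-\tau_i\varepsilon)\Psi_i(\sigma_v)P=0,\qquad m\varepsilon\Psi_i(\sigma_v)P=m\rho_{v,i}(P).
\]
The last point is non-zero because $v\notin S$. Now apply Proposition \ref{prop: V}(3).
\end{proof}

The converse rests on the following lemma, which turns vanishing at many places into a global divisibility. It is essential that $n_0$ does not depend on $z$.

\begin{lemma}\label{lem: key}
There is an integer $n_0$ such that the following hold for every even $n\ge n_0$.
\begin{enumerate}
\item There is an active place of degree $n$.
\item If $z\in A(K)$ satisfies $\rho_{v,1}(z)=0$ for a proportion at least $1/r$ of the active places $v$ of degree $n$, then $m_0z\in D_nA(K)+E(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widetilde C\to C$ be the double cover with function field $LK''$, and let $J$ be its Jacobian. Let $\widetilde g\in G\times\Z/2$ have components $g$ and the non-trivial element. We regard each $\mathbf z$ as a morphism on $\widetilde C$. All implied constants below depend only on the extension $LK''/K$. Put
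\[
\Sigma_n=\{\mathsf b\in\widetilde C(\overline\F_q):\varphi^n\mathsf b=\widetilde g\mathsf b\},\qquad
J_n=\{\mathsf d\in J(\overline\F_q):\varphi^n\mathsf d=\widetilde g\mathsf d\}.
\]
These are the sets of $\F_{q^n}$-points of a twist of $\widetilde C$ and of its Jacobian. So $\#\Sigma_n=q^n+O(q^{n/2})$. Only $O(q^{n/2})$ points of $\Sigma_n$ lie over places of degree less than $n$, as such a degree must divide $n$. For large $n$ the places of degree $n$ are unramified in $LK''$. The remaining points of $\Sigma_n$ then lie over the active places of degree $n$, with the same number over each. This proves (1).

Let $z$ be as in (2), and let $M$ be the number of $\mathsf b\in\Sigma_n$ with $\Psi_1(g)\mathbf z(\mathsf b)=0$. By Lemma \ref{lem: rho}(2),
\[
M\ge q^n/r+O(q^{n/2}).
\]
Fix one such point $\mathsf b_0$. Let $\mathbf z_*\colon J\to E^{72}$ be the homomorphism induced by $\mathbf z$, and put $\theta=\Psi_1(g)\mathbf z_*$ and $H=\theta(J_n)$. For a non-trivial character $\chi$ of $H$, the character $\chi\circ\theta$ of $J_n$ is non-trivial. The Riemann hypothesis for its $L$-function \cite[Chapter 9]{Ros02} bounds $|\sum_{\mathsf b\in\Sigma_n}\chi(\theta[\mathsf b-\mathsf b_0])|$ by $(2\gamma-2)q^{n/2}$, where $\gamma$ is the genus of $\widetilde C$. Therefore
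\[
M=\frac1{\#H}\sum_\chi\sum_{\mathsf b\in\Sigma_n}\chi\bigl(\theta[\mathsf b-\mathsf b_0]\bigr)=\frac{q^n}{\#H}+O(q^{n/2}).
\]
If $n_0$ is large enough, the two estimates force $\#H\le r$. Thus $r!\,\theta$ vanishes on $J_n$.

Let $w\in A(K)$, and let $\mathbf w^*\colon E^{72}\to J$ be the dual of $\mathbf w_*$. It is equivariant, so $\mathbf z_*\mathbf w^*$ is a matrix over $\End(E)$ which commutes with $G$. By double transitivity all its diagonal entries equal some $\alpha_0$, and all its other entries equal some $\alpha_1$. Put $\alpha=\alpha_0-\alpha_1$. Then $(z_0-z_1)_*(w_0-w_1)^*=2\alpha$. Degrees on $\widetilde C$ are twice those on $C$, so taking traces in $\End(E)$ gives
\[
\Tr\alpha=(z,w).
\]
Since $\Psi_1(1)=0$, the operator $\Psi_1(g)$ kills any matrix whose entries are all equal. Hence $\theta\mathbf w^*=\alpha\Psi_1(g)$.

As $n$ is even, $\varphi^n$ acts on $E$ as the integer $\lambda=c^{n/2}$. We have $D_n=\Phi_{12}(\lambda)$, so $\lambda^{72}\equiv1\pmod{D_n}$. Every $e\in E[D_n](\overline\F_q)$ is therefore a coordinate of a vector $\mathbf e\in E[D_n]^{72}$ with $g\mathbf e=\lambda\mathbf e=\varphi^n\mathbf e$. Then $\mathbf w^*\mathbf e\in J_n$, and we obtain
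\[
r!\,\Psi_1(\lambda)\,\alpha e=0.
\]
Differentiating $X^{72}-1=\Phi_{12}\Psi_1$ gives $72\equiv\lambda\Phi_{12}'(\lambda)\Psi_1(\lambda)\pmod{D_n}$. So $72\,r!\,\alpha$ kills $E[D_n]$. As $D_n$ is prime to $p$, this endomorphism is divisible by $D_n$ in $\End(E)$.

Taking traces, we find that $D_n$ divides $72\,r!\,(z,w)$ for every $w\in\Lambda$. The dual lattice of $\Lambda$ is contained in $\kappa^{-1}\Lambda$, so $m_0z\in D_n\Lambda$.
\end{proof}

Fix $a_0\ge1$ with $2^{a_0}\ge n_0$.

\begin{proposition}\label{prop: soundness}
Suppose that $(x,y)\in\overline{A(K)^2}$ lifts to $V(\AK)$. For each active $v$, let $\tau(v)$ be any admissible triple such that $(x_v,y_v)$ lifts to $V_{\tau(v)}(K_v)$. Then for every even $n\ge n_0$ there is a unique tile $\mathsf t(n)$ such that
\[
\tau_i(v)=\mathsf t(n)\quad\text{whenever $v$ is active and } i\deg v=n .
\]
The map $(a,b)\mapsto\mathsf t(2^a3^b)$ is a tiling of the quadrant $\{a\ge a_0,\ b\ge0\}$.
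\end{proposition}

\begin{proof}
Choose $(x',y')\in A(K)^2$ with the same reduction as $(x,y)$ at the finitely many active places of degree at most $n$. Some tile $\mathsf t$ occurs as $\tau_1(v)$ for a proportion at least $1/r$ of the active places of degree $n$. By \eqref{eq: condition} and Lemma \ref{lem: key},
\[
m_0(y'-\mathsf tx')\in D_nA(K)+E(K).
\]
Let $v$ be active with $i\deg v=n$. Lemma \ref{lem: rho}(1) gives $m_0\rho_{v,i}(y_v-\mathsf tx_v)=0$. Comparing with \eqref{eq: condition}, we get
\[
m_0\bigl(\tau_i(v)-\mathsf t\bigr)\rho_{v,i}(x_v)=0.
\]
If $\tau_i(v)\ne\mathsf t$, then the integer $m_0(\tau_i(v)-\mathsf t)$ divides $m$, which contradicts $m\rho_{v,i}(x_v)\ne0$. So $\mathsf t(n)=\mathsf t$ has the required property.

By Lemma \ref{lem: key}(1) there is an active place $v$ of degree $n$. This gives uniqueness. It also shows that $(\mathsf t(n),\mathsf t(2n),\mathsf t(3n))=\tau(v)$ is admissible, which proves the last assertion.
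\end{proof}

\subsection{Applications to the Brauer--Manin set}
Let $X_{\cT}$ be the nice variety obtained by applying Theorem \ref{thm: realisation} to the scheme $V\subset A^2\times\PP^{127}$ of Proposition \ref{prop: V}. It is computable from $\cT$, and its dimension is $2(144+127)=542$.

\begin{theorem}\label{thm: tilings}
The set $X_{\cT}(\AK)^{\Br}$ is non-empty if and only if $\cT$ tiles $\Z^2$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm: realisation}(i) and \eqref{eq: closure}, the set is non-empty if and only if some point of $\overline{A(K)^2}$ lifts to $V(\AK)$. If there is such a point, then $\cT$ tiles a quadrant by Proposition \ref{prop: soundness}, and hence it tiles $\Z^2$.

Conversely, take a tiling of $\Z_{\ge0}^2$. Define $\eta\in\widehat\Z$ by letting $\eta_\ell$ be the tile at $(a,b)$ if $\ell$ lies in the cell $(a,b)$, and $\eta_\ell=0$ if $\ell$ lies in no cell. If $\cell(n)=(a,b)$, then $\cell(2n)=(a+1,b)$ and $\cell(3n)=(a,b+1)$. So the point $(\varepsilon P,\eta P)\in\overline{A(K)^2}$ lifts to $V$ at the active places by Lemma \ref{lem: completeness}. It lifts at the other places by Proposition \ref{prop: V}(1).
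\end{proof}

Theorem \ref{thm: undecidable} follows from Theorems \ref{thm: tilings} and \ref{thm: berger}(1).

\begin{proof}[Proof of Theorem \ref{thm: orders}]
Let $R\ge1$ and write $X=X_{\cT}$. We claim that if $\cT$ tiles the square $\{0,\dots,R\}^2$, then $X(\AK)^{\Br(X)_{\le 2^R}}\ne\emptyset$.

Define $\eta$ from a tiling of the square as in the previous proof, with $\eta_\ell=0$ for the primes which lie in no cell of the square. Let $v$ be active, with $\cell(\deg v)=(a,b)$. If $a,b<R$, then $(\varepsilon P,\eta P)$ lifts to $V(K_v)$ by Lemma \ref{lem: completeness}. Otherwise, all primes in the cells $(a,b)$, $(a+1,b)$ and $(a,b+1)$ are larger than $2^R$. Change $\eta$ at these primes to the entries of some admissible triple, and call the result $\eta^{(v)}$. Then $(\varepsilon P,\eta^{(v)}P)$ lifts to $V(K_v)$. It differs from $(\varepsilon P,\eta P)$ by a torsion point of $A^2(K_v)$ whose order has only prime factors larger than $2^R$.

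We have obtained a point of $\pr(V(\AK))$. By Lemma \ref{lem: translation}, every class in $\Br(A^2)_{\le2^R}$ has the same local values at this point as at $(\varepsilon P,\eta P)$, which lies in $A^2(\AK)^{\Br}$. The claim now follows from Theorem \ref{thm: realisation}(ii).

Suppose that an algorithm as in the statement exists, and choose $R\ge1$ such that $2^R$ is at least its output on $X$. By the claim and Theorem \ref{thm: tilings}, the system $\cT$ tiles $\Z^2$ if and only if it tiles $\{0,\dots,R\}^2$. The latter condition is decidable, which contradicts Theorem \ref{thm: berger}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: noncomputable}]
Let $\cT_0$ be a tile system as in Theorem \ref{thm: berger}(2). We first fold the plane onto a quadrant. A tile of the new system $\cT$ consists of two flags $\alpha\in\{-,0,+\}$ and $\beta\in\{0,+\}$, and four tiles $t_{j,k}$ of $\cT_0$ indexed by $j,k\in\{\pm1\}$. We require $t_{1,k}=t_{-1,k}$ if $\alpha=0$, and $t_{j,1}=t_{j,-1}$ if $\beta=0$. The rules are as follows.
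\begin{itemize}
\item To the right of $(\alpha,\beta,t)$ may stand $(\alpha',\beta,t')$, where $(\alpha,\alpha')$ is one of $(-,-)$, $(-,0)$, $(0,+)$, $(+,+)$. Unless $\alpha=-$, we require that $t'_{1,k}$ may stand to the right of $t_{1,k}$, and $t'_{-1,k}$ to the left of $t_{-1,k}$.
\item Above $(\alpha,\beta,t)$ may stand $(\alpha,+,t')$. Unless $\alpha=-$, we require that $t'_{j,1}$ may stand above $t_{j,1}$, and $t'_{j,-1}$ below $t_{j,-1}$.
\end{itemize}
Call a tile a \emph{corner} if $\alpha=\beta=0$. Let $V$ and $a_0$ be attached to $\cT$ as before. A $\cT$-tiling of $\{a\ge a_0,\ b\ge0\}$ with a corner at $(a_0,0)$ is the same as a $\cT_0$-tiling of $\Z^2$: the entry $t_{j,k}$ at $(a,b)$ is the tile at $(j(a-a_0),kb)$. Any such tiling extends to $\Z_{\ge0}^2$ using tiles with $\alpha=-$.

We impose the corner by a condition at a single place. Let $v_0$ be an active place of degree $2^{a_0}$, and let $v_1,v_2$ be two further places. Let $\Gamma$ be the disjoint union of the conics attached to the quaternion algebras ramified exactly at $\{v_0,v_1\}$ and at $\{v_0,v_2\}$. Then $\Gamma(K_v)$ is empty if and only if $v=v_0$. Let $V^\circ$ be the union of the $V_\tau$ for which $\tau_1$ is a corner, and put
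\[
V'=V\times_{A^2}\bigl(V^\circ\sqcup(A^2\times\Gamma)\bigr).
\]
A point of $A^2(\AK)$ lifts to $V'$ if and only if it lifts to $V$ and its component at $v_0$ lifts to $V^\circ$. Embed $V'$ in some $A^2\times\PP^N$, and let $f\colon X\to A^2$ be given by Theorem \ref{thm: realisation}.

A $\cT_0$-tiling of $\Z^2$ gives a $\cT$-tiling of $\Z^2_{\ge0}$ with a corner at $(a_0,0)$. The associated point $(\varepsilon P,\eta P)$ lifts to $V'(\AK)$ by Lemma \ref{lem: completeness} and Proposition \ref{prop: V}(1). Hence $X(\AK)^{\Br}\ne\emptyset$.

Suppose that this set contains a computable point, with image $(x,y)$ under $f$. Proposition \ref{prop: soundness} gives a tiling $\mathsf t$ of the quadrant with a corner at $(a_0,0)$. To compute $\mathsf t(2^a3^b)$, find an active place $v$ of degree $2^a3^b$ and compute the reductions of $x_v$ and $y_v$. By \eqref{eq: condition}, the required tile is the only $j\in\{1,\dots,r\}$ with $\rho_{v,1}(y_v)=j\rho_{v,1}(x_v)$. Unfolding $\mathsf t$, we obtain a computable $\cT_0$-tiling of $\Z^2$, which is a contradiction.
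\end{proof}

\begin{thebibliography}{GAT07}

\bibitem[Ber66]{Ber66} R. Berger, \emph{The undecidability of the domino problem}, Mem. Amer. Math. Soc. \textbf{66} (1966).

\bibitem[BPP+23]{BPP23} J. Berg, C. Pagano, B. Poonen, M. Stoll, N. Triantafillou, B. Viray and I. Vogt, \emph{Brauer--Manin obstructions requiring arbitrarily many Brauer classes}, arXiv:2309.05931.

\bibitem[BV26]{BV26} F. Bernasconi and D. Valloni, \emph{Brauer--Manin obstruction from failure of Kodaira vanishing in positive characteristic}, arXiv:2605.28278.

\bibitem[CS24]{CS24} K. \v{C}esnavi\v{c}ius and P. Scholze, \emph{Purity for flat cohomology}, Ann. of Math. \textbf{199} (2024); arXiv:1912.10932.

\bibitem[CTS21]{CTS21} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem[Cre25]{Cre25} B. Creutz, \emph{Adelic Mordell--Lang and the Brauer--Manin obstruction}, arXiv:2510.25931.

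\bibitem[CVi18]{CVi18} B. Creutz and B. Viray, \emph{Degree and the Brauer--Manin obstruction}, with an appendix by A. N. Skorobogatov, Algebra Number Theory \textbf{12} (2018).

\bibitem[CVo23]{CVo23} B. Creutz and J. F. Voloch, \emph{The Brauer--Manin obstruction for nonisotrivial curves over global function fields}, with an appendix by D. R\"ossler, arXiv:2308.13075.

\bibitem[GAT07]{GAT07} C. D. Gonz\'alez-Avil\'es and K.-S. Tan, \emph{A generalization of the Cassels--Tate dual exact sequence}, Math. Res. Lett. \textbf{14} (2007).

\bibitem[Han74]{Han74} W. Hanf, \emph{Nonrecursive tilings of the plane. I}, J. Symbolic Logic \textbf{39} (1974).

\bibitem[HKT13]{HKT13} B. Hassett, A. Kresch and Yu. Tschinkel, \emph{Effective computation of Picard groups and Brauer--Manin obstructions of degree two K3 surfaces over number fields}, Rend. Circ. Mat. Palermo \textbf{62} (2013).

\bibitem[HV13]{HV13} D. Harari and J. F. Voloch, \emph{Descent obstructions and Brauer--Manin obstruction in positive characteristic}, J. Inst. Math. Jussieu \textbf{12} (2013).

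\bibitem[KT08]{KT08} A. Kresch and Yu. Tschinkel, \emph{Effectivity of Brauer--Manin obstructions}, Adv. Math. \textbf{218} (2008).

\bibitem[KT11]{KT11} A. Kresch and Yu. Tschinkel, \emph{Effectivity of Brauer--Manin obstructions on surfaces}, Adv. Math. \textbf{226} (2011).

\bibitem[LS26]{LS26} C. D. Lazda and A. N. Skorobogatov, \emph{Dichotomy for the Brauer--Manin obstruction in characteristic $p$}, arXiv:2606.14967.

\bibitem[Mil68]{Mil68} J. S. Milne, \emph{The Tate--\v{S}afarevi\v{c} group of a constant abelian variety}, Invent. Math. \textbf{6} (1968).

\bibitem[Mye74]{Mye74} D. Myers, \emph{Nonrecursive tilings of the plane. II}, J. Symbolic Logic \textbf{39} (1974).

\bibitem[Poo06]{Poo06} B. Poonen, \emph{Heuristics for the Brauer--Manin obstruction for curves}, Experiment. Math. \textbf{15} (2006).

\bibitem[Poo10]{Poo10} B. Poonen, \emph{Insufficiency of the Brauer--Manin obstruction applied to \'etale covers}, Ann. of Math. \textbf{171} (2010).

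\bibitem[PV10]{PV10} B. Poonen and J. F. Voloch, \emph{The Brauer--Manin obstruction for subvarieties of abelian varieties over function fields}, Ann. of Math. \textbf{171} (2010).

\bibitem[Ros02]{Ros02} M. Rosen, \emph{Number theory in function fields}, Grad. Texts in Math. 210, Springer, 2002.

\bibitem[Sam66]{Sam66} P. Samuel, \emph{Compl\'ements \`a un article de Hans Grauert sur la conjecture de Mordell}, Publ. Math. IH\'ES \textbf{29} (1966).

\bibitem[Val24]{Val24} D. Valloni, \emph{Differential forms and Brauer classes in positive characteristic}, arXiv:2412.01785.

\bibitem[Vir23]{Vir23} B. Viray, \emph{Rational points on varieties and the Brauer--Manin obstruction}, arXiv:2303.17796.

\end{thebibliography}

\end{document}
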